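\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
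\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Calabi--Yau orbifolds and quasi-modular forms]{Gromov--Witten theory of Calabi--Yau orbifolds with normal quantum cohomology and quasi-modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The Gromov--Witten potentials of a Calabi--Yau target are expected to be quasi-modular forms on a global moduli space \cite{BCOV,ABK}. For an elliptic curve this is a theorem of Okounkov--Pandharipande \cite{OP}. Milanov--Ruan \cite{MR}, together with Krawitz--Shen \cite{KS}, proved it for three elliptic orbifold lines, and they asked which other targets have this property. Their proof, like its extension to higher dimensions \cite{IMRS}, starts from a known mirror family. Without a mirror it is not even clear that the global moduli space exists. In this paper we construct that space from the Gromov--Witten invariants themselves, under a hypothesis on a single commutative ring.

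Let $X$ be a Calabi--Yau orbifold of dimension $d$. By this we mean a connected smooth proper Deligne--Mumford stack over $\C$ with projective coarse space, trivial generic stabilizer and $c_1=0$ in rational cohomology. We assume that its inertia stack has no odd cohomology. Let $H=\bigoplus H_p$ be the Chen--Ruan cohomology, graded so that divisors have degree $1$. Let $\Lambda$ be the ring of formal series in the Novikov variables $Q^\beta$ and in coordinates $\tau$ on the twisted part of $H_1$, and let $K$ be its fraction field. The Gromov--Witten classes \cite{CR,AGV}, summed over all degrees and over insertions of $\tau$, form a cohomological field theory (CohFT)
$$
\Omega_{g,n}\colon H^{\otimes n}\longrightarrow H^*(\Mbar_{g,n},\C)\otimes K .
$$
The coordinates of these classes in fixed complex bases are the \emph{coefficients} of $\Omega$. Each $c\in H_1$ gives a derivation $\partial_c$ of $K$. The big quantum cohomology is a ring structure on
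$$
A=H\otimes K[[t]],
$$
where $t$ denotes the coordinates on $H$. It is reduced precisely when the quantum product is generically semisimple.

The homogeneous elements of Givental's upper triangular group form a finite dimensional group $G$ (Section \ref{s:group}). It contains the propagators of \cite{BCOV}.

\begin{theorem}\label{t1}
Suppose that $A$ is reduced. Then the coefficients of $\Omega$, in all genera, lie in one finitely generated $\C$-subalgebra of $K$ which is stable under the $\partial_c$. Moreover, $\Omega$ is the value at a $K$-point $x$ of a $G$-equivariant family of CohFTs over a smooth complex $G$-variety $T$, and the orbit of $x$ is Zariski dense in $T$.
\end{theorem}

The equivariance is the holomorphic anomaly equation \eqref{hae}. Our main result is the following modularity theorem.

\begin{theorem}\label{t2}
Suppose that $A$ is normal. Then $T$ can be chosen so that:
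\begin{enumerate}
\item $M=[T/G]$ is a Deligne--Mumford stack of dimension $\dim H_1$. It carries an algebraic flat connection whose pull-back by $x$ is the quantum connection along $H_1$.
\item There is $R\in G(\overline K)$ such that the coefficients of $R\cdot\Omega$, in all genera, are rational functions on one variety of dimension $\dim H_1$.
\item All the $\Omega_{g,n}$ converge on a common non-empty open subset of $H_1$, which $x$ maps locally biholomorphically to $M$.
\item They continue meromorphically to the monodromy cover of $M$. An element $\gamma$ of the monodromy group $\Gamma$ transforms $\Omega$ into $R_\gamma\cdot\Omega$, where $R_\gamma$ is the $G$-valued function given by the genus zero formula \eqref{modular}.
\end{enumerate}
\end{theorem}

For the orbifolds of \cite{MR,IMRS} the ring $A$ is regular, since it is the ring of the critical locus of a miniversal unfolding. The theorem also applies where no mirror singularity can exist. For $d=2,3$ consider the arrangement
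\begin{equation}\label{arr}
\prod_{i\in\Z/(d+1)}x_i(x_i-x_{i+1})=0\quad\text{in }\PP^d .
\end{equation}
The double cover branched along it has a crepant resolution. This is a K3 surface for $d=2$, and a rigid Calabi--Yau threefold with $h^{1,1}=70$ for $d=3$ (arrangement no.~1 in \cite{Me}). In Section \ref{s:ex} we define a Calabi--Yau orbifold $X_d$ which is a crepant model of the quotient by the covering involution.

\begin{theorem}\label{t3}
Over $\overline K$, the spectrum of the quantum cohomology of $X_d$, restricted to $t\in H_{1/2}$, is the affine cone over
$$
\mathrm{G}(3,6)\subset\PP^{19}\ \ (d=2),\qquad\text{the spinor variety }\mathbb{S}_6\subset\PP^{31}\ \ (d=3).
$$
The ring $A$ is normal and not regular. Hence Theorem \ref{t2} holds for $X_2$ and $X_3$. The space $M$ has a dominant, generically finite rational map to the quotient of a Lagrangian Grassmannian,
$$
\mathrm{LG}(10,\textstyle\bigwedge^3\C^6)/\mathrm{SL}_6\qquad\text{and}\qquad \mathrm{LG}(16,\C^{32})/\mathrm{Spin}_{12}
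$$
respectively. These quotients have dimensions $20$ and $70$.
\end{theorem}

The first quotient is the moduli space of EPW sextics \cite{OG}. The second one carries an all-genus B-model for the quotient of a rigid threefold.

We should say what is not proved. Quasi-modularity here means the properties listed in Theorem \ref{t2}. We do not show that $\Gamma$ is discrete or that it preserves a real structure. In our completion \eqref{completion} the anti-holomorphic variable is therefore an independent variable. We expect, but do not prove, that the connection for $X_2$ contains the Gauss--Manin connection of double EPW sextics. The theorems say nothing about targets such as the quintic, whose quantum cohomology is not reduced.

\subsection{Relation to earlier work}
The modularity conjecture for Calabi--Yau orbifolds is stated in \cite{IMRS}. It is proved there for the maximal abelian quotients of Fermat hypersurfaces; see \cite{MR,MRS,SZ} for dimension one. Finite generation was predicted in \cite{YY} and proved for the quintic in \cite{CGL,GJR}. These results concern specific targets. Theorem \ref{t2} is a general criterion, in the spirit of Zhu's theorem on vertex operator algebras \cite{Z}.

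Several ideas below come from elsewhere. Higher genus is reduced to genus zero by Teleman's theorem \cite{Te}. The formulation of modularity by opposite subspaces follows \cite{CI,IMRS}. The variety $T$ is an A-model version of the space of enhanced varieties of \cite{AMSY}. That the WDVV equations imply Ramanujan-type equations for elliptic orbifold lines was shown in \cite{ST,SZ}. The key step here is a rigidity theorem for Frobenius structures (Theorem \ref{rigid}). It is related to the rigidity of Lagrangian singularities \cite{SvS}, and to Janda's proof that a quotient of two $R$-matrices is holomorphic along a generic caustic \cite{J}. The varieties in Theorem \ref{t3} are Legendrian \cite{LM}. We recognize them by their Lie algebra of quadrics, a device due to Buczy\'nski \cite{Bu}.

\section{Frobenius structures and Givental's group}

\subsection{Basic set-up}
Let $\eta$ be the Poincar\'e pairing, and write $*$ for the adjoint with respect to $\eta$. Fix a homogeneous basis $\phi_a$ of $H$, with degrees $d_a$, dual basis $\phi^a$ and coordinates $t^a$. Let $\Gr$ be the grading operator. Up to Section \ref{s:conv} we use only the following properties.
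\begin{itemize}
\item The degrees are non-negative and $H_0=\C\one$.
\item $\Omega$ has flat unit $\one$ and is \emph{graded}: the class $\Omega_{g,n}(\phi_{a_1},\dots,\phi_{a_n})$ has complex degree $(g-1)d+\sum d_{a_i}$.
\item $\partial_c\Omega_{g,n}=\pi_*\Omega_{g,n+1}(\dots,c)$ for $c\in H_1$, and the elements of $K$ killed by all $\partial_c$ are the complex numbers.
\end{itemize}
The second property expresses $c_1=0$. The third follows from the divisor equation and, for the constants, from a comparison of lowest monomials.

Put $\cO=K[[t]]$ and let $F$ be its fraction field. The potential
$$
\Phi=\sum_{n\geq3}\frac1{n!}\int_{\Mbar_{0,n}}\Omega_{0,n}(t,\dots,t)\in\cO
$$
defines the product of $A$ by $\eta(\phi_a\bullet\phi_b,\phi_c)=\Phi_{abc}$. We write $\bullet_0$ for the product at $t=0$. It is graded, so $A$ is a local ring. Put
$$
C=\sum_a(\phi_a\bullet)\,dt^a,\qquad E=\sum_a(1-d_a)t^a\frac{\partial}{\partial t^a},\qquad U=\iota_EC .
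$$
Then
\begin{equation}\label{flat}
dC=0,\qquad C\wedge C=0,\qquad dU=\Lie_EC=C-[\Gr,C].
\end{equation}

\begin{lemma}\label{distinct}
If $A$ is reduced, then the eigenvalues $u_i$ of $U$ are distinct.
\end{lemma}
\begin{proof}
Over $\overline F$ the algebra has a basis of idempotents, in which $C$ is diagonal with distinct $1$-forms as entries. By the diagonal part of the last equation in \eqref{flat}, these forms are the $du_i$.
\end{proof}

In this case $\End(H)\otimes F$ is the direct sum of $\ker(\ad U)=A\otimes F$ and of the image of $\ad U$. We call the two components \emph{diagonal} and \emph{off-diagonal}. Diagonal operators are self-adjoint, and skew-adjoint operators are off-diagonal.

\subsection{The homogeneous Givental group}\label{s:group}
Give $z$ degree $1$. Let $\cG$ be the identity component of the group of degree preserving automorphisms $\gamma(z)$ of the $\C[z^{\pm1}]$-module $H[z^{\pm1}]$ such that $\gamma^*(-z)\gamma(z)=1$. It is a product of classical groups. The elements polynomial in $z$ form a parabolic subgroup $G$, with Lie algebra $\fg$. Those of the form $1+O(z^{-1})$ form the opposite unipotent radical $G_-$.

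The group $G$ acts algebraically on graded CohFTs with unit. If $R$ is constant and $R\one=\chi\one$, then
$$
(R\cdot\Omega)_{g,n}(v_1,\dots,v_n)=\chi^{2g-2+n}\,\Omega_{g,n}(R^{-1}v_1,\dots,R^{-1}v_n).
$$
If $R(0)=1$, then $R\cdot\Omega$ is the usual sum over stable graphs \cite{PPZ}. No translation is needed, because $R\one=\one$ for degree reasons.

We recall the description of the action in genus zero \cite{G,FSZ}. Let $S(t,z)$ be the solution of $z\,dS=CS$ with $S(0,z)=1$. The cone
$$
\cL=\bigcup_t z\,T_t,\qquad T_t=S(t,z)^{-1}H[z],
$$
determines $\Phi$, and its tangent spaces are the $T_t$. The cone of $R\cdot\Omega$ is $R\cL$. In particular, the action changes the pair $(\cO,A)$ only by a homogeneous isomorphism. We denote the potential of $R\cdot\Omega$ by $R\cdot\Phi$.

Moving the origin to $\epsilon c$, where $c\in H_1$ and $\epsilon^2=0$, replaces $\cL$ by $S(\epsilon c,z)\cL=(1+\epsilon\,c\bullet_0/z)\cL$. Thus every element $Z$ of
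$$
\fp_\Phi=\{\,z^{-1}c\bullet_0+\,r\ :\ c\in H_1\otimes K,\ r\in\fg\otimes K\,\}
$$
defines a first order deformation $\delta_Z\Phi$, with cone $(1+\epsilon Z)\cL$. We have
\begin{equation}\label{Ad}
\partial_c\Phi=\delta_{c\bullet_0/z}\Phi,\qquad R\,\fp_\Phi R^{-1}=\fp_{R\cdot\Phi},\qquad R_*(\delta_Z\Phi)=\delta_{RZR^{-1}}(R\cdot\Phi).
\end{equation}

\section{Finite generation}\label{s:fg}

In this section $A$ is reduced. The product is not semisimple at $t=0$, so Givental's formula cannot be evaluated there. We first control all the Taylor coefficients of $\Phi$.

\subsection{Genus zero}

\begin{proposition}\label{fg0}
The Taylor coefficients of $\Phi$ lie in a finitely generated $\C$-subalgebra $B$ of $\overline K$.
\end{proposition}
\begin{proof}
\emph{Step 1: a differential equation.} By Lemma \ref{distinct}, the vectors $U^k\one$ with $0\le k<\dim H$ form a basis of $A\otimes F$. So the entries of $\phi_a\bullet$ are rational functions, with complex coefficients, of the entries of $U$. By \eqref{flat}, the field generated over $\C$ by the entries of $U$ is stable under all $\partial/\partial t^a$.

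Introduce new variables $v^a$ and $s$. The substitution $t=sv$ is injective on $\cO$. Hence the series
$$
y(s)=\frac{d^3}{ds^3}\Phi(sv)=\sum_{m\geq 0} y_ms^m,\qquad y_m\in K[v],
$$
and its derivatives generate a field of finite transcendence degree over $\C(v)$. Choose an equation $P(y,y',\dots,y^{(l)})=0$, with coefficients in $\C[v]$, of minimal order and degree. Its linearization $L$ along $y$ is non-zero. Note that $y_m$ is a non-zero multiple of the part of $\Phi$ of degree $m+3$.

\emph{Step 2: a recursion} (after Hurwitz \cite{Hu}). There are an integer $\kappa$ and a non-zero $p\in K[v][m]$, of degree at most $l$ in $m$, such that
$$
L(s^m)=p(m)s^{m+\kappa}+O(s^{m+\kappa+1}).
$$
We have $0=P(y)=P(y_{<m})+L(y_{\geq m})+O(s^{2m-2l})$. Take the coefficient of $s^{m+\kappa}$. We find a constant $b\geq0$ such that, for all large $m$,
\begin{equation}\label{rec}
p(m)\,y_m\in\sum\C[v]\;y_{m_1}\cdots y_{m_j},\qquad m_i<m,\quad \textstyle\sum m_i\leq m+b .
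\end{equation}
So the coefficients of $\Phi$ generate a finitely generated field $K_0$. It is stable under the $\partial_c$, because $\partial_c$ takes a coefficient of $y_m$ to a $\C$-linear combination of coefficients of $y_{m+1}$.

\emph{Step 3: the denominators.} Take one non-zero coefficient of $p$ as a polynomial in $v$. Factor it as $p_*\prod_i(m-a_i)$ over a finite extension $K_1$ of $K_0$. The constants of $K_1$ are $\C$. So for each $a_i\notin\C$ there is $c_i\in H_1$ with $\partial_{c_i}a_i\neq0$.

Choose $m_0>b+l$ so that \eqref{rec} holds for $m>m_0$, and so that $m_0>|a_i|$ whenever $a_i\in\C$. Let $B$ be a finitely generated normal domain, with fraction field $K_1$ and stable under the $\partial_c$, that contains $p_*^{-1}$, the $a_i$, the $(\partial_{c_i}a_i)^{-1}$, and the coefficients of $p,y_0,\dots,y_{m_0}$.

Let $\nu$ be the valuation at a height one prime of $B$. Extend it to $K_1[v]$ by taking the minimum over the coefficients. It suffices to prove that $\nu(y_m)\geq0$ for all $m$. If $\nu(p(m))=0$ for all $m>m_0$, this follows from \eqref{rec}.

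Otherwise $\nu(m-a_i)>0$ for some $i$ and some $m>m_0$. For each $i$ this happens for at most one $m$. When it does, $\nu(m-a_i)=1$ because $\partial_{c_i}a_i$ is a unit, and $\partial_{c_i}$ raises the order of every pole by exactly one. In particular $\sum_{m>m_0}\nu(p(m))\leq l$. Let $e_m=\max(0,-\nu(y_m))$. We claim that for $m>m_0$
$$
e_m\leq\theta_m(m-b),\qquad\text{where}\quad\theta_m=\frac1{m_0-b}\sum_{m_0<k\leq m}\nu(p(k)).
$$
In a monomial of \eqref{rec}, the sum of $m_i-b$ over the factors with $m_i>m_0$ is at most $m-b$. For one such factor this holds because $m_i<m$, and for several because $\sum m_i\le m+b$. By induction $e_m\leq\theta_{m-1}(m-b)+\nu(p(m))$, which gives the claim.

Thus $e_m\leq\theta m$ with $\theta=l/(m_0-b)<1$. On the other hand, if $e_k>0$, then applying $\partial_{c_i}^j$ gives $e_{k+j}>j$ for all $j$. This is impossible for large $j$.
\end{proof}

\subsection{Higher genus}
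Let $\Delta\in\cO$ be the discriminant of the characteristic polynomial of $U$. It is non-zero by Lemma \ref{distinct}. Let $\Delta_*$ be the coefficient of its lowest monomial in the graded lexicographic order.

\begin{lemma}\label{fgg}
Let $\Omega$ be a graded CohFT with unit over a field containing $\C$, with $A$ reduced. Its coefficients are polynomials over $\C$ in $\Delta_*^{-1}$ and the Taylor coefficients of $\Phi$.
\end{lemma}
\begin{proof}
The shifted classes $\Omega^t_{g,n}=\sum_k\frac1{k!}\pi_*\Omega_{g,n+k}(\dots,t,\dots,t)$ form a homogeneous semisimple CohFT with unit over $\overline F$. Teleman's theorem \cite{Te} (see also \cite{PPZ}) says that such a theory is obtained from its Frobenius algebra by Givental's graph sum. The $R$-matrix is determined by
$$
R_0=1,\qquad[R_{k+1},U]=(k+\Gr-d/2)R_k .
$$
Adjoin the $u_i$ to $\C[t,\Phi_{abc},\Delta^{-1}]$. The idempotents are then defined, their norms are units, and the recursion can be solved. The graph sum is symmetric in the $u_i$. So for each coefficient $f(t)\in\cO$ of $\Omega^t$ there is $k$ with $\Delta^kf\in\C[t,\Phi_{abc}]$. The number $\Delta_*^kf(0)$ is a Taylor coefficient of $\Delta^kf$.
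\end{proof}

\subsection{Proof of Theorem \ref{t1}}\label{s:T}
Regard $R\cdot\Omega$, with $R\in G$ variable, as a CohFT over $K\otimes\C[G]$. Let $\cR\subset K\otimes\C[G]$ be the $\C$-algebra generated by the Taylor coefficients of $R\cdot\Phi$. The group $G$ acts on it. By Proposition \ref{fg0} it is contained in the finitely generated domain $B'=B\otimes\C[G]$.

Choose a finitely generated $\cR'\subset\cR$ with the same fraction field. By generic freeness, $B'_f$ is free over $\cR'_f$ for some non-zero $f\in\cR'$. Then $B'_f$ meets the fraction field of $\cR'$ in $\cR'_f$. So $\cR_f=\cR'_f$ is finitely generated. After replacing $f$ by a multiple, $\cR_f$ is smooth and, by Lemma \ref{fgg}, contains all the coefficients of $R\cdot\Omega$.

Let $T\subset\Spec\cR$ be the union of the translates of $\Spec\cR_f$. Finitely many translates suffice, since $f$ lies in a finite dimensional $G$-module. A translate of a coefficient is a polynomial in the coefficients. Hence $R\cdot\Omega$ defines an equivariant CohFT $\Omega^T$ over all of $T$.

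Setting $R=1$ gives a $K$-point $x$ of $\Spec\cR$ with dense orbit. So $x$ lies in every non-empty $G$-stable open subset, in particular in $T$.

By \eqref{Ad}, the derivations $\partial_{c'}$ and $\fg$ of $K\otimes\C[G]$ act on $R\cdot\Phi$ through elements that span $\fp_{R\cdot\Phi}$. A suitable combination of them is the shift of the origin of $R\cdot\Phi$ in a given direction $c\in H_1$. This shift takes Taylor coefficients to combinations of Taylor coefficients. It is therefore a derivation of $\cR$, that is, a vector field $V_c$ on $T$. We have $\partial_c x=V_c(x)$. The image in $K$ of the coordinate ring of an affine neighborhood of $x$ is the required algebra. \qed

\medskip

For $r=r_kz^k\in\fg$ with $k\geq1$, the equivariance of $\Omega^T$ reads
\begin{multline}\label{hae}
\Lie_r\Omega^T_{g,n}(v_1,\dots,v_n)=-\sum_i\psi_i^k\,\Omega^T_{g,n}(v_1,\dots,r_kv_i,\dots,v_n)\\
+\frac12\sum_{\iota,\,a}\ \sum_{i+j=k-1}\iota_*\Big((\psi')^i(-\psi'')^j\,\Omega^T(v_1,\dots,v_n,r_k\phi_a,\phi^a)\Big).
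\end{multline}
Here $\iota$ runs over the gluing maps with one node and ordered branches, and $\psi',\psi''$ are the cotangent classes at the node. For a separating node $\Omega^T$ means the product of the classes of the two components.

\section{Rigidity of the Frobenius structure}

A \emph{first order deformation} of $\Phi$ is a series $\delta\Phi\in\cO$, without terms of degree less than $3$, such that $\Phi+\epsilon\,\delta\Phi$ satisfies the WDVV equations with the same pairing, unit and homogeneity.

\begin{theorem}\label{rigid}
If $A$ is normal, then $Z\mapsto\delta_Z\Phi$ is an isomorphism from $\fp_\Phi$ onto the space of first order deformations of $\Phi$.
\end{theorem}

We first trivialize a deformation over the semisimple locus. Then we show that the trivialization has no poles along the caustic.

\subsection{The semisimple locus}
On differential forms with values in $\End(H)\otimes F((z))$ define
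$$
\cD=z\,d-\ad C,\quad \cW=z\partial_z+\Lie_E+\ad\Gr,\quad \cE=z(z\partial_z+\ad\Gr)+\ad U .
$$
By \eqref{flat} and Cartan's formula,
\begin{equation}\label{comm}
\cD^2=0,\quad[\cW,\cD]=\cD,\quad[\cW,\cE]=\cE,\quad \cD\iota_E+\iota_E\cD=z\cW-\cE .
\end{equation}
Let $\fs$ be the space of $\xi=\sum\xi_kz^k\in\End(H)\otimes F((z))$ with $\xi^*(-z)=-\xi(z)$. So $\xi_k$ is self-adjoint for odd $k$ and skew-adjoint for even $k$. Since $\Gr-d/2$ is skew-adjoint, $\ad\Gr$ preserves these two types, while $\ad U$ exchanges them. In particular $\cW$ preserves $\fs$.

A first order deformation gives a self-adjoint $1$-form $\delta C$ with $\cD\,\delta C=0$ and $\cW\,\delta C=\delta C$.

\begin{lemma}\label{generic}
Let $A$ be reduced. Then $\cE$ is injective on $\fs$. For every first order deformation there is $\xi=\sum_{k\geq-1}\xi_kz^k\in\fs$, with $\xi_{-1}$ diagonal, such that $\cD\xi=\delta C$ and $\cW\xi=0$.
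\end{lemma}
\begin{proof}
The coefficient of $z^{k+1}$ in $\cE\xi$ is
\begin{equation}\label{Ek}
[U,\xi_{k+1}]+(k+\ad\Gr)\,\xi_k .
\end{equation}
Note that $\ad\Gr$ takes diagonal operators to off-diagonal ones. Suppose $\cE\xi=0$, and let $\xi_k$ be the lowest non-zero coefficient. It is diagonal, and the diagonal part of \eqref{Ek} gives $k\xi_k=0$. But a diagonal $\xi_0$ is both self-adjoint and skew-adjoint. This proves injectivity.

Next we solve $\cE\xi=-\iota_E\delta C$, beginning with a diagonal $\xi_{-1}$. Suppose the off-diagonal part of $\xi_k$ is known and has the right type. If $k$ is odd, the diagonal part of the equation at $z^{k+1}$ determines the diagonal part of $\xi_k$. If $k$ is even, we set the diagonal part of $\xi_k$ to zero. The diagonal part of the equation then holds, because $[\Gr,\xi_k]$ is skew-adjoint. In both cases the off-diagonal part of the equation determines the off-diagonal part of $\xi_{k+1}$, which has the right type.

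By \eqref{comm} we have $\cE\cW\xi=(\cW-1)\cE\xi=0$, so $\cW\xi=0$. Put $\beta=\cD\xi-\delta C$. Then $\cD\beta=0$, $\cW\beta=\beta$, and $\iota_E\beta=-\cE\xi-\iota_E\delta C=0$. The last identity in \eqref{comm} gives $\cE\beta=z\beta$, that is, $\cE(\beta/z)=0$. The components of $\beta/z$ lie in $\fs$, so $\beta=0$.
\end{proof}

\subsection{Extending across the caustic}

\begin{lemma}\label{extend}
Let $A$ be normal and let $\xi\in\End(H)\otimes F((z))$. If $\cD\xi$ has coefficients in $\cO$, then so does $\xi$.
\end{lemma}
\begin{proof}
Let $s\in\cO$ be a prime element. Call an element of $F$ regular if it lies in $\cO_{(s)}$. It suffices to show that $\xi$ is regular. Suppose it is not. After subtracting regular terms and multiplying by a power of $z$, we have $\xi=\xi_0+z\xi_1+\cdots$ with $\xi_0$ not regular, while
$$
[C,\xi_0]\qquad\text{and}\qquad d\xi_0-[C,\xi_1]
$$
are regular. Put $f=\xi_0(\one)$. Applying $[\phi_a\bullet,\xi_0]$ to $\one$ shows that $\xi_0-f\bullet$ is regular. So we may assume that $\xi_0=f\bullet$, where $f$ lies in the field $A\otimes F$ and not in $A_{(s)}$.

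Choose $\partial=\partial/\partial t^a$ such that $s$ does not divide $\partial s$, and extend it to a derivation of the field $A\otimes F$. For any $h,h'$ in this field,
\begin{equation}\label{trace}
\tr\big((h\bullet)\,\partial(h'\bullet)\big)=\Tr(h\,\partial h'),
\end{equation}
where $\Tr$ is the field trace to $F$. Indeed, the projections $P_i$ onto the idempotents satisfy $\tr(P_j\,\partial P_i)=0$. Multiply the $dt^a$-component of $d\xi_0-[C,\xi_1]$ by $h\bullet$, with $h\in A_{(s)}$, and take the trace. The commutator drops out, so $\Tr(h\,\partial f)$ is regular. Hence $\partial f$ lies in the inverse different of $A_{(s)}$ over $\cO_{(s)}$. By \eqref{trace}, so does $\partial h'$ for every $h'\in A_{(s)}$.

Since $A$ is normal, $A_{(s)}$ is a Dedekind domain. It has a valuation $w$ with $w(f)=-j<0$. Put $e=w(s)$. The residue characteristic is zero, so $w\geq1-e$ on the inverse different. The element $u=f^es^j$ is a quotient of two elements of $A_{(s)}$ of valuation zero. Hence $w(\partial u/u)\geq1-e$. From
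$$
e\,\frac{\partial f}{f}=\frac{\partial u}{u}-j\,\frac{\partial s}{s}
$$
we get $w(\partial f)=-j-e<1-e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Given a deformation, take $\xi$ from Lemma \ref{generic}. By Lemma \ref{extend} we have $\xi=z^{-1}h\bullet+\,\rho$, with $h\in A$ and $\rho\in\End(H)\otimes\cO[[z]]$. Since $\cW\xi=0$, the value $Z=\xi|_{t=0}$ lies in $\fp_\Phi$. By homogeneity each Taylor coefficient in $t$ is a Laurent polynomial in $z$, so the products below make sense.

Both $\xi S$ and $\delta S$ solve $z\,dY=CY+(\delta C)S$. Comparing them at $t=0$ gives $\delta S=\xi S-SZ$. Therefore
$$
\delta(S^{-1})=ZS^{-1}-S^{-1}\xi=ZS^{-1}+\sum_a h^a\frac{\partial S^{-1}}{\partial t^a}-S^{-1}\rho .
$$
So the deformation takes $T_t$ to $(1+\epsilon Z)T_{t+\epsilon h}$. Its cone is $(1+\epsilon Z)\cL$, which means that $\delta\Phi=\delta_Z\Phi$.

Suppose now that $\delta_Z\Phi=0$. Then $1+\epsilon Z$ permutes the spaces $T_t$, so $\xi=SZS^{-1}$ has at most a simple pole in $z$. It lies in $\fs$ and satisfies $\cD\xi=\cW\xi=0$. By \eqref{comm} we get $\cE\xi=0$. Hence $\xi=0$ and $Z=0$.
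\end{proof}

\section{The global moduli space and modular transformations}

In this section $A$ is normal, and we prove Theorem \ref{t2}.

\subsection{The moduli space}
The variety $T$ is open in $\Spec\cR$. So its tangent space at the $K$-point $x$ embeds in the space of first order deformations of $\Phi$. By Theorem \ref{rigid}, the vector fields $V_c$ and $\fg$ identify this tangent space with $(H_1\oplus\fg)\otimes K$. The locus where they form a frame is open, and it is $G$-stable by \eqref{Ad}. Replace $T$ by this locus. Then $G$ acts with finite stabilizers, and $M=[T/G]$ has dimension $\dim H_1$.

Define an algebraic $1$-form $\Theta$ on $T$, with values in the Lie algebra of $\cG$, by
$$
\Theta(V_c)=z^{-1}c\bullet_0,\qquad\Theta(r)=r\quad(r\in\fg).
$$
Here $\bullet_0$ is the product of $\Omega^T$. By \eqref{Ad}, the pull-back of $d-\Theta$ to the orbit $R\cdot x$ is the gauge transform by $R$ of the quantum connection $\partial_c-z^{-1}c\bullet_0$. The orbit is dense, and the $\partial_c$ and $\fg$ span the tangent spaces along it. Hence $d-\Theta$ is flat. It is $G$-equivariant and $\Theta(r)=r$, so it descends to $M$. Setting $z=1$ gives a flat bundle of rank $\dim H$. This proves (1).

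Let $T'\subset T$ be a locally closed subvariety of dimension $\dim H_1$ which is transversal to the orbits. Then $G\cdot T'$ is open, so it contains $x$. Thus $R\cdot x\in T'$ for some $R\in G(\overline K)$. This point is generic in $T'$, because the orbit of $x$ is dense. This proves (2).

\subsection{Convergence}\label{s:conv}
We use a theorem of Malgrange \cite{Ma}. Let $u\in\C[[s]]$ solve a polynomial differential equation of order $l$. If the linearization along $u$ has order $l$ and has a regular singularity at $s=0$, then $u$ converges.

Fix an ample class $\omega$ which is integral on curve classes. For $y$ in the torus of Novikov variables and $c$ in the twisted part of $H_1$, substitute
$$
Q^\beta=y^\beta s^{\omega\cdot\beta},\qquad\tau=sc .
$$
The coefficients of $\Omega$ become power series in $s$ whose terms are regular functions of $(y,c)$. Choose $f\in\cR$ with $x\in\Spec\cR_f\subset T$. For $(y,c)$ in a dense Zariski open set, $f(x)$ specializes to a non-zero series. We then obtain a $\C((s))$-point $x_s$ of $T$ with
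$$
s\frac{dx_s}{ds}=V_{\omega+sc}(x_s).
$$
The $V_c$ commute. By \eqref{Ad}, a bracket $[r,V_c]$ is a combination of the frame fields whose coefficients are polynomials in the structure constants of $\bullet_0$. At $x_s$ these lie in $\C[[s]]$. So the linearization of this system along $x_s$ is regular singular.

Let $u\in\C[[s]]$ be the specialization of an element of $\cR$. Let $K_u$ be the differential field that it generates over $\C(s)$. The linearization of the minimal differential equation of $u$ presents the differential module $\Omega^1_{K_u/\C(s)}\otimes\C((s))$. This is a submodule of the corresponding module for the field $\C(s,x_s)$, which in turn is a quotient of $x_s^*\Omega^1_T$. Hence it is regular singular, and $u$ converges.

Apply this to $f$ and to finitely many elements which, with $f^{-1}$, generate $\cR_f$. By Baire's theorem, on some open set of $(y,c)$ the coefficients of $s^k$ in these series are bounded by $N^{k+1}$ for a fixed $N$. So they converge, summed by degree, on an open subset of $H_1$. We may assume that $f\ne0$ there. All other coefficients of $\Omega$ are polynomials in these series and $f^{-1}$. The resulting holomorphic map to $T$ is an integral manifold of the $V_c$. These are transversal to the orbits, which proves (3).

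\subsection{Modular transformations}
Let $Y$ be the multivalued $\cG$-valued solution of $dY=\Theta Y$ on $T$ that equals $1$ at a chosen point of this integral manifold. Along the integral manifold, $Y$ is a fundamental solution of the quantum connection, and it takes values in $G_-$.

Let $\widetilde T\to T$ be the covering formed by the germs of $Y$. Its deck group is the monodromy group $\Gamma\subset\cG$. The action of $G$ lifts to $\widetilde T$, and
$$
Y(Rp)=R\,Y(p),\qquad Y(\gamma p)=Y(p)\,\gamma^{-1}.
$$
The quotient $\widetilde M=\widetilde T/G$ is the monodromy cover of $M$.

The set $G\cdot G_-$ is open and dense in $\cG$. So for $(m,P)$ outside a proper analytic subset of $\widetilde M\times\cG$, there is a unique $p\in\widetilde T$ over $m$ with $Y(p)P\in G_-$. Define $\Omega(m,P)=\Omega^T(p)$. It is meromorphic in $m$ and rational in $P$, and $\Omega(m,1)$ is the analytic continuation of the Gromov--Witten classes. By construction
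\begin{equation}\label{completion}
\Omega(\gamma m,\gamma P)=\Omega(m,P),\qquad\gamma\in\Gamma .
\end{equation}
Write $S(m)=Y(p)\in G_-$ for the point $p$ attached to $(m,1)$. Taking $P=\gamma^{-1}$ in \eqref{completion}, we get
\begin{equation}\label{modular}
\Omega(\gamma m,1)=R_\gamma(m)\cdot\Omega(m,1),\qquad\text{where}\quad R_\gamma(m)\,S(m)\,\gamma^{-1}\in G_- .
\end{equation}
This completes the proof of Theorem \ref{t2}. \qed

\begin{remark}
For $d=1$ the group $\cG$ has a factor $\mathrm{SL}_2$ acting on $H_0\oplus H_1$. The corresponding block of $R_\gamma$ is triangular, with the usual automorphy factor and its inverse on the diagonal. Then \eqref{modular} has the form of the transformation law of \cite[Section 4]{MR}. The function $\Omega(m,P)$ corresponds to the completion of \cite[Section 5]{MR}, with $P$ in place of the conjugate modulus.
\end{remark}

\section{The orbifolds $X_2$ and $X_3$}\label{s:ex}

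\subsection{The geometry}
Consider the wheel graph with rim vertices $i\in\Z/(d+1)$ and a hub. The hyperplanes $x_i=0$ and $x_i=x_{i+1}$ of \eqref{arr} correspond to the spokes and the rim edges. For each vertex $v$, the hyperplanes of the edges not containing $v$ meet in a point $P_v$. Let $Y_d$ be the blow-up of $\PP^d$ at these $d+2$ points and then, if $d=3$, along the four triple lines $x_i=x_{i+1}=0$.

This is the minimal wonderful model of the arrangement \cite{DP}. Its boundary has simple normal crossings. Every non-empty intersection of boundary divisors is connected, and its cohomology, like that of $Y_d$, is generated by the classes of the boundary divisors.

Let $D_1,\dots,D_n$ be the boundary divisors, omitting for $d=3$ the one over $(1:1:1:1)$. Thus $n=10$ or $16$. The $D_i$ still span $H^2(Y_d)$. A center of codimension $k$ lying on $j$ hyperplanes has crepant coefficient $j/2-(k-1)$. This is $1/2$ for each $D_i$ and $0$ for the omitted divisor. So $2K_{Y_d}+\sum D_i=0$. Define $X_d$ to be the stack obtained from $Y_d$ by taking a square root of each $D_i$. It is a Calabi--Yau orbifold.

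Let $\sigma_i$ be the unit of the twisted sector of $D_i$. The $\sigma_i$ form a basis of $H_{1/2}$. In the Chen--Ruan ring $\sigma_i^2=[D_i]/2$, and a product of distinct $\sigma_i$ is the unit of the sector of the corresponding intersection, or zero if that is empty. Hence the $\sigma_i$ generate $H$.

Let $\ft_0=\{m\in\C^n:\sum m_i[D_i]=0\}$ and put $w_i(m)=m_i$. An element of $\ft_0$ is given by numbers $m_e$ on the edges whose sum is zero. For $d=3$ their sum over the rim must also vanish. The coefficient of an exceptional divisor is the sum of the $m_e$ over the hyperplanes containing its center. So $\dim\ft_0=5$ or $6$.

\begin{lemma}\label{weights}
The $2n$ forms $\pm w_i$ are the weights of $\bigwedge^3\C^6$ for $d=2$, and of a half-spin representation of $\mathfrak{so}_{12}$ for $d=3$. The sums $w_e+w_{e'}$, where $e$ and $e'$ are two edges of a triangle, are roots. Their reflections generate the Weyl group.
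\end{lemma}
\begin{proof}
Let a subset of $\{1,\dots,6\}$ stand for the vector with entries $\frac12$ on the subset and $-\frac12$ elsewhere.

For $d=2$ the graph is the complete graph on four vertices. Assign to its three pairs of opposite edges the pairs $\{123,124\}$, $\{345,346\}$, $\{561,562\}$. These six vectors sum to zero. The sum of $12a$, $34b$ and $56c$ is $abc$. So the four triangles give, up to sign, the eight remaining triples.

For $d=3$ use the following table. Each of its first two rows sums to zero, and the last two rows are computed from the first two.
$$
\begin{array}{c|cccc}
i&0&1&2&3\\ \hline
x_i=0&\emptyset&1234&1256&3456\\
x_i=x_{i+1}&1356&45&23&1246\\
x_i=x_{i+1}=0&13&1245&2356&46\\
P_i&2345&26&1346&15
\end{array}
$$
These subsets and their complements are all the even subsets.

In both cases the weights have square $3/2$, and non-proportional weights have product $\pm1/2$. The three weights of a triangle sum to a weight, so their mutual products are $-1/2$. Hence $w_e+w_{e'}$ is a root. The lattice generated by these roots contains each $2w_e$. Since any two edges are linked by a chain of triangles, it contains all sums of an even number of the $\pm w_e$. Every weight is a sum of an odd number of them, so this lattice is the whole root lattice. In a simply laced root system, roots that generate the root lattice also generate the Weyl group.
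\end{proof}

\subsection{The Lie algebra of quadrics}
This subsection applies also to $X_1=\PP^1(2,2,2,2)$, with $n=4$. Restrict the quantum product to $t=\sum t_i\sigma_i$. By homogeneity we get a graded algebra
$$
A'=H\otimes\Lambda[t_1,\dots,t_n],\qquad\deg t_i=\tfrac12 .
$$
Its part $V$ of degree $1/2$ is a free $\Lambda$-module with basis $\sigma_i,t_i$. Let $\fm$ be the maximal ideal of $\Lambda$. By Nakayama's lemma the map $\Sym V\to A'$ is surjective. So the space $\fh\subset\Sym^2V$ of quadrics in its kernel is a direct summand. Setting $t=0$ identifies $\fh$ with the kernel of $\Sym^2H_{1/2}\otimes\Lambda\to H_1\otimes\Lambda$.

The bracket $\{t_i,\sigma_j\}=\delta_{ij}$ identifies $\Sym^2V$ with $\mathfrak{sp}(V)$.

\begin{lemma}\label{lie}
The space $\fh$ is a Lie subalgebra. If $N_c\in\Sym^2V$ maps to $c\in H_1$, then $\fh$ is stable under $\partial_c+\{N_c,\cdot\}$.
\end{lemma}
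\begin{proof}
By \eqref{flat}, the operators $t_i$ and $\hat\sigma_i=\sigma_i\bullet-z\,\partial/\partial t_i$ define an action of the Weyl algebra on $A'[z]$. Symmetrically ordered quadrics satisfy $[\hat q,\hat q']=z\widehat{\{q,q'\}}$. A quadric $q$ lies in $\fh$ if and only if the image of $\hat q$ is divisible by $z$. The commutator of two operators with this property has image divisible by $z^2$. This gives the first claim.

The operator $c\bullet-z\partial_c-\hat N_c$ has the same property. Its commutator with $\hat q$ is $-z$ times the operator of $\partial_cq+\{N_c,q\}$. This gives the second claim.
\end{proof}

We need only two Gromov--Witten invariants. Both can be read off from the potential of $X_1$ in \cite{ST}:
\begin{equation}\label{two}
\langle\sigma_i,\sigma_i,\sigma_i,\sigma_i\rangle_{0,4,0}=-\tfrac14,\qquad\langle\sigma_1,\sigma_2,\sigma_3,\sigma_4\rangle_{0,4,1}=1 .
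\end{equation}
Modulo $\fm$ only constant maps contribute to $\sigma_i\bullet\sigma_j$. Its component along $\one$ vanishes, because a general point of $X_d$ lies on no $D_k$. Its component along $\sigma_k$ counts constant maps to a general point of $D_k$, so it is given by the first number in \eqref{two}. Put $\sigma_i'=\sigma_i+t_i/2$. Then, modulo $\fm$,
$$
\sigma_i\bullet\sigma_i'=[D_i]/2,\qquad\sigma_i\bullet\sigma_j=0\quad\text{if }D_i\cap D_j=\emptyset .
$$
Hence $\fh/\fm\fh$ is spanned by the $\sigma_i\sigma_j$ with $D_i\cap D_j=\emptyset$ and by the $\sum m_i\sigma_i\sigma_i'$ with $m\in\ft_0$.

\begin{lemma}\label{pillow}
For $X_1$, the trace form of $V$ is non-degenerate on $\fh\otimes K$.
\end{lemma}
\begin{proof}
In degree one each of the four sectors must be inserted. So modulo $Q^2$
$$
\sigma_1\bullet\sigma_2=Q(2t_4\sigma_3+2t_3\sigma_4+t_3t_4)=4Q(\sigma_3'\sigma_4'-\sigma_3\sigma_4).
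$$
Thus $\fh$ has a basis consisting of lifts of a basis of $\ft_0$ and six elements
$$
q_{ij}=\sigma_i\sigma_j-4Q\,\sigma_k'\sigma_l'+O(Q^2),\qquad\{i,j,k,l\}=\{1,2,3,4\}.
$$
The trace form is non-degenerate on $\ft_0$, and the lifts of $\ft_0$ pair with the $q_{ij}$ to $O(Q)$. We have $\tr(q_{ij}q_{kl})=aQ+O(Q^2)$ with $a\neq0$, while the other pairings among the $q_{ij}$ are $O(Q^2)$. So the Gram determinant has order exactly $6$ in $Q$.
\end{proof}

\subsection{Identifying the Lie algebra}
Now let $d=2$ or $3$.

\begin{lemma}\label{torus}
There is a basis $y_i,y_i'$ of $V$ lifting $\sigma_i,\sigma_i'$, with the same brackets, in which the diagonal elements of $\fh$ are
$$
\ft=\Big\{\sum m_iy_iy_i'\ :\ m\in\ft_0\otimes\Lambda\Big\}.
$$
\end{lemma}
\begin{proof}
Lift a general element of $\ft_0$ to $h\in\fh$. By Lemma \ref{weights} its eigenvalues on $V$ are distinct modulo $\fm$. By Hensel's lemma it has an eigenbasis $y_i,y'_i$ as required. The projection of $\mathfrak{sp}(V)$ onto the diagonal elements is a polynomial in $\ad h$, so it preserves $\fh$. Hence the diagonal part $\ft$ of $\fh$ is a direct summand of $\Lambda^n$ that lifts $\ft_0$.

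In the new basis, the operator of Lemma \ref{lie} is the derivative $\partial_c$ of the coefficients plus an inner derivation. A bracket with a diagonal element has zero diagonal part. So $\ft\subset\Lambda^n$ is stable under all $\partial_c$. Its basis in reduced echelon form is therefore constant.
\end{proof}

Thus $\fh=\bigoplus\fh_\alpha$ is a sum of weight spaces for $\ft_0$, and $\fh_0=\ft$. We scale the action so that $y_i$ has weight $w_i$.

\begin{lemma}\label{sl2}
Let $e,e'$ be two edges of a triangle and put $\alpha=w_e+w_{e'}$. There are $q\in\fh_\alpha$ and $q'\in\fh_{-\alpha}$ such that $\{q,q'\}$ is a non-zero multiple of the coroot of $\alpha$.
\end{lemma}
\begin{proof}
Let $v$ be the common vertex of $e$ and $e'$. Projection from $P_v$ is a morphism $Y_d\to\PP^{d-1}$. A general fiber meets exactly four of the $D_i$, each once and transversally. They are $D_e$, $D_{e'}$ and two others, $D_k$ and $D_l$. If $v$ has valency $3$, the latter correspond to the third edge at $v$ and to $P_v$. If $v$ has valency $4$, they correspond to two adjacent spokes. In both cases
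$$
D_e\cap D_{e'}=D_k\cap D_l=\emptyset,\qquad w_k+w_l=-\alpha .
$$
Choose $q\in\fh_\alpha$ lifting $\sigma_e\sigma_{e'}$ and $q'\in\fh_{-\alpha}$ lifting $\sigma_k\sigma_l$. Call the indices other than $e,e',k,l$ vertical.

The general fiber of $X_d\to\PP^{d-1}$ is $X_1$. Let $\Lambda_v$ be the quotient of $\Lambda$ in which $\tau=0$, and $Q^\beta=0$ unless $\beta$ is contracted. A genus zero map in a contracted class that meets a given general fiber lies in that fiber. The virtual classes agree, since the normal bundle is trivial. Hence over $\Lambda_v$ the restriction to the fiber is a homomorphism of quantum rings. It kills the vertical $\sigma_i$.

So over $\Lambda_v$ each $h\in\fh$ has the form $\bar h+\sum\sigma_i\ell_i$. Here $i$ runs over the vertical indices, the $\ell_i$ are linear, and $\bar h$ lies in the Lie algebra of $X_1$. The map $h\mapsto\bar h$ is a homomorphism of Lie algebras.

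Take a general $h\in\ft_0\subset\ft$. Modulo $\fm$, the non-zero eigenvalues of $\ad\bar h$ are the six distinct numbers $(w_i+w_j)(h)$, with $i\ne j$ in $\{e,e',k,l\}$. So $\pm\alpha(h)$ are simple eigenvalues of $\ad\bar h$, with eigenvectors $\bar q$ and $\bar q'$. By Lemma \ref{pillow} we get $\tr(\bar q\bar q')\neq0$. Since $\tr(\{\bar q,\bar q'\}\bar h)=\alpha(h)\tr(\bar q\bar q')$, it follows that $\{q,q'\}\neq0$.

Finally $\{q,q'\}\in\ft$, and $\tr(\{q,q'\}m)=\alpha(m)\tr(qq')$ for all $m\in\ft_0$. The trace form on $\ft_0$ is a non-zero multiple of the Weyl invariant form. The lemma follows.
\end{proof}

\begin{proposition}\label{ident}
Over $\overline K$, the pair $(\fh,V)$ is $(\mathfrak{sl}_6,\bigwedge^3\overline K{}^6)$ for $d=2$, and $\mathfrak{so}_{12}$ with a half-spin representation for $d=3$.
\end{proposition}
\begin{proof}
Lemma \ref{sl2} gives $\mathfrak{sl}_2$-triples in $\fh$. Their reflections preserve the set of weights of every finite dimensional $\fh$-module. By Lemma \ref{weights} they generate the Weyl group of type $A_5$ or $D_6$. This group permutes the weights of $V$ transitively, and the weights have multiplicity one. So $V$ is irreducible. Hence $\fh\subset\mathfrak{sp}(V)$ is semisimple, with Cartan subalgebra $\ft$. Its roots include all those of $A_5$ or $D_6$.

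Every root $\gamma$ of $\fh$ is a sum of two weights, so $(\gamma,\gamma)$ is $2$, $4$ or $6$. Moreover $2(w,\gamma)/(\gamma,\gamma)$ must be an integer for every weight $w$. If $(\gamma,\gamma)=6$, this number takes the value $1/3$. If $(\gamma,\gamma)=4$, then four weights have $(w,\gamma)=\pm2$ and the others have $(w,\gamma)\in\{0,\pm1\}$. But
$$
\sum_w(w,\gamma)^2=\frac{3n}{\dim\ft_0}\,(\gamma,\gamma)=24\text{ or }32,
$$
which exceeds $16$. So the value $\pm1$ occurs, and integrality fails again. Hence there are no other roots.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Let $\widehat Z\subset V^*$ be the cone over the closed orbit, which is $\mathrm{G}(3,6)$ or $\mathbb{S}_6$. It is a normal variety of dimension $n$, and its ideal is generated by $\fh\subset\Sym^2V$ (Kostant's theorem; see \cite{Bu,LM}). So $A'\otimes\overline K$ is a quotient of its coordinate ring. Since $A'\otimes\overline K$ also has dimension $n$, the two rings are equal.

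The ring $A$ is free over $\cO$, hence Cohen--Macaulay. Its quotient by the coordinates other than the $t_i$ is the completion of $A'\otimes K$ at the vertex. A point of this slice at which the slice is regular is a regular point of $\Spec A$. So the singular locus of $\Spec A$ meets the slice only in the vertex, and it has codimension at least $n$. By Serre's criterion $A$ is normal. It is not regular, because $\widehat Z$ has codimension $n$ and $\dim\fh>n$ minimal equations, so it is not a complete intersection.

It remains to describe $M$. The equations $t_i=0$ define a Lagrangian subspace $L\subset V^*$. The pair $(\widehat Z,L)$ depends only on the graded pair $(\cO,A)$. Indeed, $V$ is the part of degree $1/2$ of the quotient of $A$ by the coordinates of non-positive weight, and the $t_i$ span the part that comes from $\cO$. So the pair is constant along $G$-orbits, and it defines a rational map from $M$ to the quotient in the theorem.

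The tangent space of the Lagrangian Grassmannian at $L$ is $\Sym^2H_{1/2}$, and its quotient by $\fh$ is $H_1$. By Lemma \ref{lie}, the derivation $\partial_c$ moves $L$ relative to $\widehat Z$ by the Hamiltonian $\pm N_c$. The class of $N_c|_{t=0}$ in $H_1$ is $c$. So the differential of our map at $x$ is an isomorphism. The dimensions are $55-35=20$ and $136-66=70$. \qed

\end{document}
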